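# Approximate cocycle superrigidity for Bernoulli actions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that cocycle superrigidity of Bernoulli actions, with countable or scalar targets, passes to the ultrapower action whenever the acting group is an infinite property (T) group or a product of two non-amenable groups. We deduce superrigidity for approximate, ultrapower and weak orbit equivalence. We also show that each infinite property (T) group has continuum many weakly conjugate actions whose ultrapowers are not orbit equivalent, and we calculate the second cohomology of the Bernoulli actions of $SL(n,\mathbb Z)$, $n\ge 9$, and of many product groups.

## 1. Introduction

Popa's cocycle superrigidity theorems ([P2], [P3]) apply to the Bernoulli actions $\Gamma\curvearrowright^\sigma X$ of infinite property (T) groups, and of products of a non-amenable group with an infinite group. They say in particular that every cocycle with countable or scalar target is cohomologous to a group morphism. If $\Gamma$ has no non-trivial finite normal subgroup, it follows that any orbit equivalence (OE) between $\sigma$ and another free probability measure preserving (pmp) action comes from a conjugacy.

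Aaserud and Popa investigated in [AP] how much of such rigidity survives approximation. Fix a free ultrafilter $\omega$ on $\mathbb N$, and let $\sigma^\omega$ be the ultrapower action on $A^\omega$, where $A=L^\infty(X)$. Two actions are *$\omega$-conjugate* (resp. *$\omega$-OE*) if some isomorphism intertwines their ultrapowers (resp. the full groups of their ultrapowers). They are *app-conjugate* (resp. *app-OE*) if that isomorphism can be taken of ultraproduct form. *Weak conjugacy* and *weak-OE* only require each action, resp. Cartan inclusion, to embed in the ultrapower of the other.

It is shown in [AP, 5.1–5.3] that $\omega$-OE implies $\omega$-conjugacy for suitable strongly ergodic actions of some special groups, such as mapping class groups and certain amalgams of lattices. The proof relies on the OE rigidity theorems of [K1], [K2], [CK], [MS], which put almost no restriction on the action. Popa's theorems cannot be used in this way, since separable sub-actions of $\sigma^\omega$ need not be Bernoulli. The untwisting of approximate cocycles of Bernoulli actions was therefore left open [AP, 5.7.2]. So were the conjecture that $H^1(\sigma^\omega)=H^1(\sigma)$ for the Bernoulli actions of certain property (T) groups, and the question whether every infinite property (T) group has two free ergodic actions that are not $\omega$-OE.

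In this paper we settle these three problems. We work with a class $\mathcal C$ that contains all infinite property (T) groups and all products of two non-amenable groups (see 2.4). Our main result states that for $\Gamma\in\mathcal C$ the ultrapower of any Bernoulli action is cocycle superrigid, with arbitrary countable targets and with scalar targets (Theorem 4.3). For instance, if $c_n:\Gamma\to\mathcal U(A)$ satisfy
$$\lim_\omega\|c_n(g)\sigma_g(c_n(h))-c_n(gh)\|_2=0,\quad\forall g,h\in\Gamma,$$
then there are a character $\chi$ of $\Gamma$ and unitaries $w_n\in A$ such that
$$\lim_\omega\|c_n(g)-\chi(g)w_n^*\sigma_g(w_n)\|_2=0,\quad\forall g\in\Gamma.$$
This fails for $\mathbb Z\times\mathbb F_3$ and $\mathbb Z^2\rtimes\mathbb F_3$, although Popa's theorems apply to both groups (see 6.4.1).

It follows that if $\Gamma\in\mathcal C$ has no non-trivial finite normal subgroup, then the shift $\Gamma\curvearrowright X_0^\Gamma$ is $\omega$-OE and app-OE superrigid. It is also superrigid for weak-OE: any free action of any countable group that is weakly OE to it is weakly conjugate to it. When $\Gamma$ has property (T), app-OE even implies conjugacy (Theorem 5.2). We further calculate the first cohomology of the ultrapowers of Bernoulli actions and of some of their quotients (Theorem 5.3). Each finitely generated group in $\mathcal C$ thus has continuum many free mixing actions that are all weakly conjugate but mutually non $\omega$-OE (Corollary 5.4).

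Our last application concerns second cohomology. Popa asked in [P2, 6.6] whether $H^2(\sigma)=H^2(\Gamma,\mathbb T)$ for Bernoulli actions of property (T) groups. Jiang [J] found counterexamples of cohomological dimension two, and noted that the calculation of $H^2(\sigma)$ remained open. We prove the equality for $SL(n,\mathbb Z)$, $n\ge9$, and for all products $\Gamma_0\times C$ with $\Gamma_0\in\mathcal C$ and $C$ infinite (Theorem 6.3). We know of no earlier calculation of $H^2(\sigma)$ for a non-treeable Bernoulli action.

There are two obstacles to the main theorem. The first is that Popa's deformation is not continuous on the ultrapower, so that errors accumulate when it is iterated. We replace the iteration by the intermediate value theorem, applied to the distance between cohomology classes. The closest earlier work is Peterson's [Pe], which combines local rigidity with connectedness for property (T) subfactors of ultrapower II$_1$ factors, assuming that the relative commutant is a factor. Here spectral gap takes the place of that assumption.

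The second obstacle is that, for an infinite discrete target, the untwisting maps and the resulting morphisms could escape to infinity. We exclude this by means of an entropy inequality for factors of i.i.d. processes, due to Csóka, Harangi and Virág [CHV].

## 2. Basics on ultrapowers of Bernoulli actions

We set up here the notation for approximate cocycles and record the spectral gap estimates used throughout. For any pmp action we write $\sigma_g(f)=f\circ g^{-1}$, and we use the same symbol on ultrapowers.

**2.1. Definitions.** 1° A *Bernoulli action* is an action $\Gamma\curvearrowright(X_0,\mu_0)^I$, where $X_0$ is a non-trivial standard probability space and $I$ is a non-empty countable $\Gamma$-set with amenable stabilizers. It is *plain* if $I=\Gamma$. Both notions are preserved by restriction to subgroups.

2° The target $G$ will be either a countable group $\Lambda$ or the circle $\mathbb T$. We view $G$ inside the unitary group of $P=L(\Lambda)$, resp. $P=\mathbb C$. For a pmp $\Gamma$-space $Y$, let $G(Y)$ be the group of measurable maps $Y\to G$. Let $G_\omega(Y)$ be the group of unitaries in $(L^\infty(Y)\bar\otimes P)^\omega$ represented by sequences in $G(Y)$.

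These groups carry a bi-invariant, $\Gamma$-invariant metric $d$. For $G=\mathbb T$ we put $d(u,v)=\|u-v\|_2$. For $G=\Lambda$ we put $d(u,v)=\frac12\|u-v\|_2^2$, which on $\Lambda(Y)$ is the measure of $\{u\ne v\}$. If $u,v\in\Lambda_\omega(Y)$, the sets $\{u_n=v_n\}$ define a projection $[u=v]\in L^\infty(Y)^\omega$ of trace $1-d(u,v)$.

3° An element of $G_\omega(Y)$ is *constant* if it is represented by constant maps. The constants form the group $\mathbb T$, resp. the set theoretic ultrapower $\Lambda^\omega$.

We call $u\in\Lambda_\omega(Y)$ *tight* if $\sum_{\lambda\in\Lambda}[u=\lambda]=1$. The tight elements form a subgroup, and they correspond to the partitions of $1$ in $L^\infty(Y)^\omega$ indexed by $\Lambda$. If $Y$ has no atoms, they are exactly the elements represented by sequences of maps with a common distribution. All elements of $\mathbb T_\omega(Y)$ count as tight.

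4° A *generalized cocycle* is a map $c:\Gamma\to G_\omega(Y)$ such that
$$c_g\sigma_g(c_h)=\nu(g,h)\,c_{gh}$$
for some scalars $\nu(g,h)\in\mathbb T$, called its *defect*. It is a *cocycle* if $\nu=1$. **When $G=\Lambda$, defects and characters are always taken to be trivial.** We put $c^w_g=wc_g\sigma_g(w)^{-1}$. We say that $c$ *untwists* on a subgroup $H$ if there is $w\in G_\omega(Y)$ with $c^w_g$ constant for all $g\in H$.

The $\omega$-cocycles of [AP, 5.7.2] are the cocycles with tight values. Such a cocycle can be *$\omega$-untwisted*, in the sense of [AP], if $c^w$ is a morphism $\Gamma\to G$ for some tight $w$.

**2.2. Lemma.** *For every non-amenable countable group $H$ there are a finite symmetric set $F_H\subset H$ containing $e$, and a constant $\kappa=\kappa_H$, with the following properties.*

*1° If $J$ is an $H$-set with amenable stabilizers, then $\|a\|\le\kappa\max_{g\in F_H}\|ga-a\|$ for all $a\in\ell^2(J)$.*

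*2° Let $H\curvearrowright Y$ be pmp, let $H\curvearrowright Z$ be Bernoulli, and let $E$ denote integration over $Z$. For any $u_g,v_g\in G(Y)$ and $\xi\in L^2(Y\times Z;L^2P)$,*
$$\|\xi-E\xi\|_2\le\kappa\max_{g\in F_H}\|u_g\sigma_g(\xi)v_g-\xi\|_2 .$$
*The same inequality holds in the ultrapower.*

*Proof.* The representations $\ell^2(J)$ are weakly contained in the regular representation. This gives 1°.

For 2°, choose an orthonormal basis of the $L^2$-space of the base of $Z$ that contains $1$. The non-constant vectors $(e_j)_{j\in J}$ of the resulting product basis of $L^2(Z)$ are permuted by $H$, with amenable stabilizers. Write $\xi-E\xi=\sum_j\xi_j\otimes e_j$ and put $a(j)=\|\xi_j\|_2$. The coefficient of $u_g\sigma_g(\xi)v_g$ at $gj$ has norm $a(j)$. Hence $\|ga-a\|\le\|u_g\sigma_g(\xi)v_g-\xi\|_2$, and 1° applies. No cocycle identity was used, so the inequality passes to the limit along $\omega$. ∎

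**2.3. Corollary.** *Let $\Gamma\curvearrowright Y$ be pmp, $\Gamma\curvearrowright Z$ Bernoulli and $H\subset\Gamma$ non-amenable.*

*1° Suppose that $w\in G_\omega(Y\times Z)$ satisfies $u_g\sigma_g(w)v_g=w$ for all $g\in H$, where $u_g,v_g\in G_\omega(Y)$. Then $w\in G_\omega(Y)$.*

*2° Every projection $p\in L^\infty(Z)^\omega$ satisfies $\tau(p)(1-\tau(p))\le\kappa_H^2\max_{g\in F_H}\|\sigma_g(p)-p\|_2^2$. In particular, $H$ is ergodic on $L^\infty(Z)^\omega$.*

*3° For a generalized cocycle $c:\Gamma\to G_\omega(Z)$, the set $\Gamma_c=\{g\mid c_g\text{ is constant}\}$ is a subgroup. It contains every $g$ for which $g\Gamma_cg^{-1}\cap\Gamma_c$ is non-amenable.*

*Proof.* In 1°, the lemma gives $\lim_\omega\|w_n-Ew_n\|_2=0$. By Fubini's theorem there are points $z_n\in Z$ such that the maps $w_n(\cdot,z_n)$ represent $w$. Part 2° is the lemma for $\xi=p$.

In 3°, it is clear that $\Gamma_c$ is a subgroup. If $h$ and $h'=g^{-1}hg$ lie in $\Gamma_c$, then $c_h\sigma_h(c_g)=c_gc_{h'}$ up to a scalar. So 1° applies to $w=c_g$, with $Y$ a point. ∎

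**2.4. Definition.** Following [T], a subgroup $H\subset\Gamma$ is *$q^*$-normal* if the elements $g$ with $gHg^{-1}\cap H$ non-amenable generate $\Gamma$. It is *$wq^*$-normal* if $\Gamma$ is reached from $H$ by a transfinite chain of such inclusions. We let $\mathcal C$ be the smallest class of countable groups that contains $\Gamma$ in each of the following cases:

(a) $\Gamma$ has a non-amenable normal subgroup $N$ such that $(\Gamma,N)$ has relative property (T);

(b) $\Gamma$ is generated by two commuting non-amenable subgroups;

(c) $\Gamma$ has a $wq^*$-normal subgroup in $\mathcal C$;

(d) $\Gamma$ is generated by two subgroups in $\mathcal C$ whose intersection is non-amenable.

Every group in $\mathcal C$ is non-amenable. By (d), the class contains the amalgams of higher rank lattices in [AP, 5.2]. By (b) and (c), it contains the mapping class groups of closed orientable surfaces of genus at least $3$. Indeed, the handles support commuting non-amenable subgroups, and each Lickorish generator commutes with one of these.

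## 3. Untwisting approximate cocycles

In this section we untwist cocycles without regard to tightness. We begin by showing that nearby cocycles are cohomologous. For separable actions such statements are familiar (cf. [P2], [F], [I], and [GIT] for product groups), and our proof adapts those arguments.

In Lemmas 3.1 and 3.2, the pair $(\Gamma,N)$ is of one of two types:

(A) as in 2.4(a);

(B) $\Gamma$ is generated by $N$ and a subgroup $N_0$ commuting with it, both finitely generated and non-amenable.

In either case $N$ is normal and non-amenable.

**3.1. Lemma.** *Let $\Gamma\curvearrowright Z$ be Bernoulli. There are a finite set $S\subset\Gamma$ and $\eta>0$ with the following property. If $c,c':\Gamma\to G_\omega(Z)$ are generalized cocycles with the same defect, and $d(c_g,c'_g)\le\eta$ for $g\in S$, then there are $w\in G_\omega(Z)$ and a character $\chi$ of $\Gamma$ such that*
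$$c_g=\chi(g)\,(c')^w_g,\quad\forall g\in N\cup S.$$

*Proof.* The formula $\pi(g)\xi=c_g\sigma_g(\xi)(c'_g)^{-1}$ defines a unitary representation of $\Gamma$ on $L^2((L^\infty(Z)\bar\otimes P)^\omega)$. In type (A), we choose $S,\eta$ by relative property (T), so that the vector $1$ is within $1/20$ of an $N$-invariant vector. In type (B), we let $S=F_{N_0}\cup S_N$, where $S_N$ is a finite symmetric generating set of $N$, and we put $\kappa=\kappa_{N_0}$. We take $\eta<1/2$, and small enough for the estimates below.

*The case $G=\Lambda$.* We claim that
$$d(c_h,c'_h)\le1/200,\quad\forall h\in N.\tag{3.1.1}$$
In type (A) this holds because $\|c_h-c'_h\|_2=\|\pi(h)1-1\|_2\le1/10$.

In type (B), put $p_g=[c_g=c'_g]$. For $g\in F_{N_0}$ and $h\in N$ we have $c_g\sigma_g(c_h)=c_h\sigma_h(c_g)$, and likewise for $c'$. So $\sigma_g(p_h)$ and $p_h$ agree under the projection $p_g\sigma_h(p_g)$, whose trace is at least $1-2\eta$. By 2.3.2°,
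$$\tau(p_h)(1-\tau(p_h))\le2\kappa^2\eta .$$
For small $\eta$, the number $\tau(p_h)$ therefore avoids the interval $[1/200,199/200]$. On the other hand $\tau(p_e)=1$, and $|\tau(p_{hs})-\tau(p_h)|\le\eta$ for $s\in S_N$. Induction on the length of $h$ gives (3.1.1).

Let $\xi$ be the element of minimal norm in the closed convex hull of $\pi(N)1$. It is an $N$-invariant contraction with $\|\xi-1\|_2\le1/10$. Represent it by contractions $\xi_n$, viewed as maps from $Z$ to the unit ball of $\ell^2\Lambda$. The functions $z\mapsto\|\xi_n(z)\|_{\ell^\infty}$ define an $N$-invariant element of $L^\infty(Z)^\omega$. By 2.3.2° this element is a scalar, and it is at least $9/10$.

Thus, outside sets of measure tending to $0$ along $\omega$, the vector $\xi_n(z)$ has one coefficient of modulus $>4/5$, while all its other coefficients have modulus $<3/5$. Let $w_n(z)\in\Lambda$ be the position of the large coefficient, with $w_n(z)=e$ if there is none. Invariance of $\xi$ gives $c_h\sigma_h(w)(c'_h)^{-1}=w$ for $h\in N$. In other words, $c''=(c')^w$ agrees with $c$ on $N$.

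Moreover, $w_n(z)=e$ whenever $\|\xi_n(z)-1\|_2<1/5$, so Chebyshev's inequality gives $d(w,1)\le1/4$. For $g\in S$ we get $d(c_g,c''_g)\le\eta+1/2<1$, whence $[c_g=c''_g]\ne0$. For $h\in N$ we have
$$\sigma_h(c_g)=c_h^{-1}c_g\,\sigma_g(c_{g^{-1}hg}),$$
and the same formula holds for $c''$. The projection $[c_g=c''_g]$ is thus $N$-invariant, and so it equals $1$.

*The case $G=\mathbb T$.* Now $b=c(c')^{-1}$ is a cocycle and $\pi(g)\xi=b_g\sigma_g(\xi)$. It suffices to find a common eigenvector $\xi\neq0$ for $\pi(N)$. Indeed, $|\xi|$ is then $N$-invariant, hence a scalar, and $w=\xi/|\xi|$ is unitary. The cocycle $\chi(g)=w^{-1}b_g\sigma_g(w)$ is scalar on $N$, so it is a character of $\Gamma$ by 2.3.3°.

In type (A) we already have an invariant vector. In type (B), consider
$$\Delta=\sum_{g\in F_{N_0}}(\pi(g)-1)^*(\pi(g)-1),\qquad r=|F_{N_0}|\,\eta^2,$$
and assume that $\kappa^2r<1/9$. Since $\langle\Delta1,1\rangle\le r$, the spectral subspace $\mathcal E$ of $\Delta$ for $[0,r]$ is non-zero. It is invariant under $\pi(N)$, because $N$ commutes with $N_0$. We show that $\dim\mathcal E=1$.

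A unit vector $\xi\in\mathcal E$ satisfies $\|\sigma_g|\xi|-|\xi|\|_2\le\|\pi(g)\xi-\xi\|_2\le\sqrt r$ for $g\in F_{N_0}$. By 2.2.2°,
$$\tau(|\xi|)^2\ge1-\kappa^2r>8/9 .$$
Suppose that $\xi,\zeta\in\mathcal E$ were orthonormal. The average of $|s\xi+t\zeta|$ over the unit vectors $(s,t)\in\mathbb C^2$ is $\frac23(|\xi|^2+|\zeta|^2)^{1/2}$, whose trace is at most $\frac23\sqrt2=\sqrt{8/9}$. This contradicts the preceding inequality. ∎

For a function $f$ on $X$, we write $f(x)$ and $f(y)$ for its two copies on $X\times X$, and similarly in the ultrapower.

**3.2. Lemma.** *Let $\Gamma\curvearrowright X=X_0^I$ be Bernoulli and let $c:\Gamma\to G_\omega(X)$ be a generalized cocycle. There are $w\in G_\omega(X\times X)$ and a character $\chi$ such that*
$$c_g(x)=\chi(g)\,w\,c_g(y)\,\sigma_g(w)^{-1},\quad\forall g\in N.\tag{3.2.1}$$

*Proof.* Let $Z=X\times X\times[0,1]^I$, which is Bernoulli, and take $S,\eta$ from 3.1. For $(x,y,s)\in Z$ and $t\in[0,1]$, define $x^t\in X$ by $x^t_i=y_i$ if $s_i<t$, and $x^t_i=x_i$ otherwise. The map $(x,y,s)\mapsto x^t$ is equivariant and measure preserving. It therefore induces an isometric equivariant morphism $\alpha_t:G(X)\to G(Z)$, and we have $\alpha_0(f)=f(x)$, $\alpha_1(f)=f(y)$. For each fixed $f$ the path $t\mapsto\alpha_t(f)$ is continuous. This is clear when $f$ depends on finitely many coordinates, and follows in general by density.

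Write $c_g=(c_{n,g})_n$ and define
$$\varphi_n(t)=\inf_{w,\chi}\ \max_{g\in S}\ d\big(\alpha_0(c_{n,g}),\ \chi(g)\,w\,\alpha_t(c_{n,g})\,\sigma_g(w)^{-1}\big),$$
where $w$ runs over $G(Z)$ and $\chi$ over the characters of $\Gamma$. We have $\varphi_n(0)=0$. Since $d$ is bi-invariant, each $\varphi_n$ is continuous.

For any sequence $\mathbf t=(t_n)$ in $[0,1]$, the formula $\alpha_{\mathbf t}(c)_g=(\alpha_{t_n}(c_{n,g}))_n$ defines a generalized cocycle with the same defect as $c$. Suppose that $\lim_\omega\varphi_n(t_n)<\eta$. Choosing almost minimizing $w_n,\chi_n$, we get $w\in G_\omega(Z)$ and $\chi=\lim_\omega\chi_n$ such that $\chi\,\alpha_{\mathbf t}(c)^w$ is $\eta$-close to $\alpha_0(c)$ on $S$. By 3.1, after changing $w$ and $\chi$,
$$\alpha_0(c)_g=\chi(g)\,\alpha_{\mathbf t}(c)^w_g,\quad\forall g\in N\cup S.\tag{3.2.2}$$
In particular $\lim_\omega\varphi_n(t_n)=0$. So, whatever the sequence $\mathbf t$, the limit $\lim_\omega\varphi_n(t_n)$ never lies in $(0,\eta)$.

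If $\lim_\omega\varphi_n(1)>0$, choose $0<\varepsilon<\min(\eta,\lim_\omega\varphi_n(1))$. For $\omega$-almost every $n$, the intermediate value theorem gives $t_n$ with $\varphi_n(t_n)=\varepsilon$. This is impossible. Hence $\lim_\omega\varphi_n(1)=0$, and (3.2.2) holds for $t_n=1$. This is (3.2.1) with $w\in G_\omega(Z)$. By 2.3.1°, applied with $Y=X\times X$, we have in fact $w\in G_\omega(X\times X)$. ∎

**3.3. Theorem.** *If $\Gamma\in\mathcal C$ and $\Gamma\curvearrowright X$ is Bernoulli, then every generalized cocycle $c:\Gamma\to G_\omega(X)$ untwists on $\Gamma$.*

*Proof.* We first show that $c$ untwists on $N$ if $(\Gamma,N)$ is of type (A) or (B). This step is an ultrapower version of [P2, Theorem 3.1] and [F, Theorem 3.4].

Take $w,\chi$ from 3.2, and put $v=w(x,y)w(x',y)^{-1}\in G_\omega(X^3)$. By (3.2.1),
$$c_g(x)\,\sigma_g(v)\,c_g(x')^{-1}=v,\quad\forall g\in N.$$
By 2.3.1°, $v$ depends only on $(x,x')$. We can thus write $w(x,y)=v(x,x')w(x',y)$ in $G_\omega(X^3)$.

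By Fubini's theorem, this identity persists when we fix a suitable value $x'_n$ of $x'$ in the $n$-th term of the representing sequences. We obtain $w=a(x)^{-1}b(y)$ with $a,b\in G_\omega(X)$. Now (3.2.1) reads
$$c^a_g(x)=\chi(g)\,c^b_g(y),\quad\forall g\in N.$$
Fixing $y$ in the same way shows that $c^a_g$ is constant for $g\in N$.

We now go through the cases of Definition 2.4. In case (a), we may assume by the above that $N\subset\Gamma_c$, and then $\Gamma_c=\Gamma$ by 2.3.3°.

In case (b), let $\Gamma_1,\Gamma_2$ be the commuting subgroups, and choose finitely generated non-amenable subgroups $N_0\subset\Gamma_1$, $N\subset\Gamma_2$. Restricting $c$ to $N_0N$, we see that we may assume $N\subset\Gamma_c$. By 2.3.3°, $\Gamma_c$ contains $\Gamma_1$, which centralizes $N$. It then contains $\Gamma_2$, which centralizes $\Gamma_1$.

It remains to see that the conclusion of the theorem is preserved by the operations (c) and (d). For (c) this follows from 2.3.3°. For (d), let $\Gamma=\langle\Gamma_1,\Gamma_2\rangle$, with $c$ constant on $\Gamma_1$ and $c^w$ constant on $\Gamma_2$. On $\Gamma_1\cap\Gamma_2$ we have $c^w_g\sigma_g(w)c_g^{-1}=w$, so $w$ is constant by 2.3.1°. Hence $c$ is constant on $\Gamma_2$ as well. ∎

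## 4. $\omega$-cocycle superrigidity

For $G=\Lambda$, Theorem 3.3 only provides a morphism into $\Lambda^\omega$, and an untwisting element that may not be tight. We correct both defects by an entropy argument. Shannon entropy is denoted by $\operatorname{Ent}$.

The next lemma is a case of the inequalities in [CHV]. We include their proof for completeness.

**4.1. Lemma.** *Let $\Gamma\curvearrowright X=X_0^I$ be Bernoulli, and let $F\subset\Gamma$ be a finite set such that $|FW|\ge6|W|$ for all finite $W\subset I$. Then every finite valued measurable map $a$ on $X$ satisfies*
$$\operatorname{Ent}\big((\sigma_g(a))_{g\in F}\big)\ge6\operatorname{Ent}(a).$$

*Proof.* By continuity of entropy, we may assume that $a$ depends on finitely many coordinates. Let $(s_i)_{i\in I}$ be independent uniform labels in $[0,1]$. For a finite valued $b$ depending on finitely many coordinates, put
$$h(b,i)=\mathbb E_s\big[\operatorname{Ent}(b\mid x_j: s_j<s_i)-\operatorname{Ent}(b\mid x_j: s_j\le s_i)\big].$$
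The coordinates being independent, $h(b,\cdot)$ is finitely supported, and telescoping gives $\sum_ih(b,i)=\operatorname{Ent}(b)$. The bracket is a conditional mutual information. It is therefore non-negative, and it does not increase when $b$ is replaced by a function of $b$. Also $h(\sigma_g(a),gi)=h(a,i)$.

For $b=(\sigma_g(a))_{g\in F}$ and $r>0$, it follows that
$$\{i\mid h(b,i)>r\}\supset F\cdot\{i\mid h(a,i)>r\}.$$
Comparing cardinalities and integrating over $r$ proves the lemma. ∎

**4.2. Proposition.** *Let $\Gamma$ be non-amenable and $\Gamma\curvearrowright X$ Bernoulli. Let $c:\Gamma\to\Lambda_\omega(X)$ be a cocycle with tight values, and suppose that $c^a$ is constant on $\Gamma$ for some $a\in\Lambda_\omega(X)$. Then there is a constant $\lambda\in\Lambda^\omega$ such that $\lambda a$ is tight and $c^{\lambda a}$ takes values in $\Lambda$.*

*Proof.* The map $\delta=c^a$ is a morphism $\Gamma\to\Lambda^\omega$, and
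$$\sigma_g(a)=\delta_g^{-1}\,a\,c_g .\tag{4.2.1}$$
The main point is that the distributions of the maps $a_n$ have atoms of mass bounded away from $0$.

Applying 2.2 to indicator functions, we get
$$|F_\Gamma W|\ge\Big(1+\frac1{2\kappa^2}\Big)|W|,\qquad\mu(F_\Gamma B)\ge\mu(B)+\frac{\mu(B)(1-\mu(B))}{2\kappa^2},$$
for finite $W\subset I$ and measurable $B\subset X$. So a power $F$ of $F_\Gamma$ satisfies the hypothesis of 4.1. Put $\varepsilon=1/|F|$. A higher power $F'\supset F$ satisfies $\mu(F'B)\ge1-\varepsilon/2$ whenever $\mu(B)\ge1/2$.

By tightness and (4.2.1), there is a finite set $Q\subset\Lambda$ with the following property. For $\omega$-almost every $n$, on a set $\Omega_n$ of measure at least $1-\varepsilon/2$, we have
$$c_{n,g}(x)\in Q,\qquad\sigma_g(a_n)(x)=\delta_{n,g}^{-1}\,a_n(x)\,c_{n,g}(x),\qquad\forall g\in F'.\tag{4.2.2}$$

Fix such an $n$. List the values of $a_n$ as $\lambda_1,\lambda_2,\dots$, with masses $p_1\ge p_2\ge\cdots$. Let $m$ be the least integer with $p_1+\dots+p_m\ge1/2$. Put
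$$B=a_n^{-1}\{\lambda_1,\dots,\lambda_m\},\qquad\Omega=\Omega_n\cap F'B,$$
so that $\mu(\Omega)\ge1-\varepsilon$.

For each $x\in\Omega$ there is $g\in F'$ with $\sigma_g(a_n)(x)\in\{\lambda_1,\dots,\lambda_m\}$. By (4.2.2), $a_n$ takes at most $|F'||Q|m$ values on $\Omega$. Using (4.2.2) again, the tuple $(\sigma_g(a_n))_{g\in F}$ takes at most $Lm$ values on $\Omega$, where $L=|F'||Q|^{|F|+1}$ does not depend on $n$.

We now coarsen $a_n$. If $a_n(x)=\lambda_i$, put $\bar a(x)=*$ when $i<m$, and $\bar a(x)=i \bmod m$ when $i\ge m$. Thus $\bar a$ takes at most $m+1$ values. For $i\ge m$ we have $p_i\le(p_{i-m+1}+\dots+p_i)/m$, so each residue class has mass at most $1/m$. The total mass of the residue classes exceeds $1/2$. Hence
$$\operatorname{Ent}(\bar a)\ge\tfrac12\log m .$$
We apply 4.1, and bound the joint entropy by conditioning on the partition $\{\Omega,X\setminus\Omega\}$:
$$3\log m\le\operatorname{Ent}\big((\sigma_g(\bar a))_{g\in F}\big)\le\log2+\log(Lm)+\varepsilon|F|\log(m+1)\le\log(4Lm^2).$$
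It follows that $m\le4L$, and so $p_1\ge1/(2m)\ge1/(8L)$.

After multiplying $a$ on the left by a constant, which conjugates $\delta$, we may therefore assume that $[a=e]\ne0$. Consider the non-zero projection $q=\sum_{\lambda\in\Lambda}[a=\lambda]$ and the subgroup $H=\delta^{-1}(\Lambda)$. Since each $c_g$ is tight, (4.2.1) shows that $\sigma_g(q)=q$ for $g\in H$, and that $\sigma_g(q)q=0$ for $g\notin H$. Thus $H$ has index at most $1/\tau(q)$, and so it is non-amenable. By 2.3.2° we get $q=1$, and then $H=\Gamma$. ∎

**4.3. Theorem.** *Let $\Gamma\in\mathcal C$, let $\Gamma\curvearrowright X$ be a Bernoulli action, and let $G$ be any countable group or $\mathbb T$. For every cocycle $c:\Gamma\to G_\omega(X)$ with tight values, there are a tight $w\in G_\omega(X)$ and a morphism $\delta:\Gamma\to G$ such that*
$$w\,c_g\,\sigma_g(w)^{-1}=\delta(g),\quad\forall g\in\Gamma .$$
*In particular, the action is $\omega$-cocycle superrigid in the sense of [AP, 5.7.2], for every free ultrafilter $\omega$.*

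*Proof.* For $G=\mathbb T$ this is contained in 3.3. For countable $G$, combine 3.3 and 4.2. ∎

## 5. $\omega$-OE rigidity and first cohomology

In this section $\Gamma\curvearrowright^\sigma X$ is a plain Bernoulli action of a group $\Gamma\in\mathcal C$, and $A=L^\infty(X)$. Full groups are denoted by square brackets. The passage from cocycles to orbit equivalence follows the usual argument (cf. [P2]).

**5.1. Proposition.** *Assume that $\Gamma$ has no non-trivial finite normal subgroup. Let $\rho$ be a free trace preserving action of a countable group $\Lambda$ on $A^\omega$, with $[\rho]=[\sigma^\omega]$. Then there are an isomorphism $\delta:\Gamma\to\Lambda$ and $\phi\in[\sigma^\omega]$ such that $\phi\,\sigma^\omega_g\,\phi^{-1}=\rho_{\delta(g)}$ for all $g\in\Gamma$.*

*Proof.* Countably many projections suffice to express each action piecewise in terms of the other, and to witness the freeness of both. Choose a separable von Neumann subalgebra $L^\infty(\tilde X)\subset A^\omega$ that contains them and is invariant under both actions. On $\tilde X$ we get free actions $gx$ and $\lambda*x$ with the same orbits.

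Define $z(g,x)\in\Lambda$ by $gx=z(g,x)*x$. Then $c_g(x)=z(g,g^{-1}x)$ is a cocycle with tight values in $\Lambda_\omega(X)$. Take $w,\delta$ from 4.3, and enlarge the subalgebra so that it contains the projections $[w=\lambda]$. We have $w(gx)z(g,x)=\delta(g)w(x)$. Hence $\phi(x)=w(x)*x$ satisfies
$$\phi(gx)=\delta(g)*\phi(x).$$

If $W$ is a level set of $w$ of positive measure, then $\phi$ is injective on $W$. The translates of $W$ by $\ker\delta$ are therefore disjoint. So $\ker\delta$ is finite, hence trivial.

If $\phi(x')=\phi(x)$, then $x'=gx$ for some $g$, and $\delta(g)=e$ by freeness. Thus $\phi$ is injective, and it belongs to the full group. In particular it maps almost every orbit onto itself, which forces $\delta(\Gamma)=\Lambda$. Finally, the piecewise formula for $\phi$ defines an element of $[\sigma^\omega]$ that satisfies the same intertwining relation on $A^\omega$. ∎

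Recall from [AP, 2.7, 4.7] that if a free pmp action $\Lambda\curvearrowright Y$, with $B=L^\infty(Y)$, is weakly OE to $\sigma$, then there is a *non-degenerate Cartan embedding* $B\rtimes\Lambda\subset A^\omega\rtimes\Gamma$. This means that $B\subset A^\omega$, that the normalizer of $B$ normalizes $A^\omega$, and that $B\rtimes\Lambda$ and $A^\omega$ together generate $A^\omega\rtimes\Gamma$.

**5.2. Theorem.** *Assume that $\Gamma\in\mathcal C$ has no non-trivial finite normal subgroup, and let $\Lambda\curvearrowright^\rho Y$ be any free pmp action of a countable group.*

*1° Every $\omega$-OE (resp. app-OE) between $\sigma$ and $\rho$ is an $\omega$-conjugacy (resp. app-conjugacy) composed with an element of $[\sigma^\omega]$.*

*2° If $\rho$ is weakly OE to $\sigma$, then $\Lambda\simeq\Gamma$ and $\rho$ is weakly conjugate to $\sigma$.*

*3° If $\Gamma$ has property (T) and $\rho$ is app-OE to $\sigma$, then $\rho$ is conjugate to $\sigma$.*

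*Proof.* 1° If $\theta:A^\omega\to B^\omega$ is an $\omega$-OE, apply 5.1 to $\theta^{-1}\rho^\omega\theta$. Then $\theta\phi$ is an $\omega$-conjugacy. Elements of $[\sigma^\omega]$ are of ultraproduct form (see the proof of [AP, 5.1]), so $\theta\phi$ is of this form whenever $\theta$ is.

2° Under the embedding above, the canonical unitaries of $\Lambda$ implement an action $\tilde\rho$ on $A^\omega$ that extends $\rho$. This action is free because $\rho$ is free. By non-degeneracy, $A^\omega\rtimes\Gamma=A^\omega\rtimes_{\tilde\rho}\Lambda$, and so $[\tilde\rho]=[\sigma^\omega]$. By 5.1 there is an isomorphism $\delta:\Gamma\to\Lambda$ such that $\rho\circ\delta$ embeds in $\sigma^\omega$. Conversely, by the theorem of Abért and Weiss [AW], a plain Bernoulli action of an infinite group embeds in the ultrapower of every free pmp action of that group.

3° By 1°, the two actions are app-conjugate, and in particular $\rho$ is ergodic. App-conjugate free ergodic actions of a property (T) group are conjugate [AP, 3.11]. ∎

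We turn to the group $H^1_\omega(\sigma)=H^1(\sigma^\omega)$ of classes of $\mathcal U(A^\omega)$-valued cocycles, which is an $\omega$-OE invariant [AP, 5.4.2°]. As in [AP], $Z^1(\sigma)^\omega\subset Z^1(\sigma^\omega)$ is the subgroup represented by sequences of true cocycles.

Given a non-trivial compact metrizable abelian group $K$, let $\sigma_K$ be the action of $\Gamma$ on $K^\Gamma/K$, where $K$ acts by diagonal translation. This action is free and mixing. For property (T) groups, the first cohomology of such quotients was calculated in [P1], following [PS].

**5.3. Theorem.** *For $\Gamma\in\mathcal C$ we have $Z^1(\sigma^\omega)=Z^1(\sigma)^\omega$ and $Z^1(\sigma_K^\omega)=Z^1(\sigma_K)^\omega$. Moreover,*
$$H^1_\omega(\sigma)=H^1(\sigma)=\operatorname{Char}(\Gamma),\qquad H^1_\omega(\sigma_K)\simeq\operatorname{Char}(\Gamma)\times\hat K^\omega,$$
*where $\hat K^\omega$ is the set theoretic ultrapower of the dual group.*

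*Proof.* By 4.3, each cocycle of $\sigma^\omega$ has the form $c_g=\chi(g)w^{-1}\sigma_g(w)$. By 2.3.1°, distinct characters are not cohomologous. Together with the fact that every true cocycle is cohomologous to a character (see 6.1.1°, whose proof uses only Sections 2 and 3), this proves the statements about $\sigma$.

Now take $X=K^\Gamma$. Let $\beta$ be the action of $K$ on $A$, and let $B=A^K$. Suppose that $c_g=\chi(g)w^{-1}\sigma_g(w)$ lies in $B^\omega$ for all $g$. For every sequence $(k_n)$ in $K$, the unitary $(\beta_{k_n}(w_n)w_n^*)_n$ is $\Gamma$-invariant, hence a scalar. Therefore
$$\lim_\omega\ \min_{k\in K}|\tau(\beta_k(w_n)w_n^*)|=1 .$$
Decompose $w_n=\sum_{\psi\in\hat K}w_{n,\psi}$ into eigenvectors of $\beta$. Then
$$\int_K|\tau(\beta_k(w_n)w_n^*)|^2\,dk=\sum_\psi\|w_{n,\psi}\|_2^4\le\max_\psi\|w_{n,\psi}\|_2^2 .$$
So there are $\psi_n\in\hat K$ with $\lim_\omega\|w_n-w_{n,\psi_n}\|_2=0$.

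The $\psi$-eigenspace is $u_\psi L^2(B)$, where $u_\psi(x)=\psi(x_e)$. It follows that $w=ub$, with $u=(u_{\psi_n})_n$ and $b\in\mathcal U(B^\omega)$. Hence $c\in Z^1(\sigma_K)^\omega$, and the morphism
$$\operatorname{Char}(\Gamma)\times\hat K^\omega\to H^1_\omega(\sigma_K),\qquad(\chi,(\psi_n))\mapsto\big[g\mapsto\chi(g)u^{-1}\sigma_g(u)\big]$$
is onto.

If such a cocycle equals $b^{-1}\sigma_g(b)$ with $b\in\mathcal U(B^\omega)$, then $ub^{-1}$ is a scalar by 2.3.1°. So $\chi=1$ and $u\in B^\omega$. Since $u_\psi\perp B$ for $\psi\ne1$, we get $\psi_n=1$ for $\omega$-almost every $n$. The morphism is thus injective. ∎

**5.4. Corollary.** *Every finitely generated group in $\mathcal C$, in particular every infinite property (T) group, has continuum many free mixing pmp actions that are mutually weakly conjugate and mutually non $\omega$-OE (thus also non app-OE).*

*Proof.* For a non-empty set $\mathcal P$ of primes, take $K=\prod_{p\in\mathcal P}(\mathbb Z/p\mathbb Z)^{\mathbb N}$. The actions $\sigma_K$ are free quotients of Bernoulli actions, so they are weakly conjugate by [AW]. For each prime $p$, the group $\operatorname{Char}(\Gamma)$ has only finitely many elements of order $p$. By 5.3, $H^1_\omega(\sigma_K)$ has infinitely many elements of order $p$ if and only if $p\in\mathcal P$. ∎

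## 6. Second cohomology and open problems

Let $\Gamma\curvearrowright^\sigma X$ again be a plain Bernoulli action. We write $H^2(\sigma)=Z^2(\sigma)/B^2(\sigma)$ for the group $H^2(\Gamma,\mathcal U(L^\infty(X)))$, and give cochains the topology of pointwise $\|\cdot\|_2$-convergence. We will use the $\Gamma$-modules
$$M(X^k)=\mathcal U(L^\infty(X^k))/\mathbb T .$$

**6.1. Lemma.** *Let $\Gamma\in\mathcal C$.*

*1° $H^0(\Gamma,M(X^k))=H^1(\Gamma,M(X^k))=0$ for all $k\ge1$.*

*2° $B^2(\sigma)$ is closed in $Z^2(\sigma)$.*

*3° The map $H^2(\Gamma,M(X))\to H^2(\Gamma,M(X^2))$ induced by $f\mapsto f(y)f(x)^{-1}$ is injective.*

*Proof.* 1° Since $X^k$ is Bernoulli, we may take $k=1$. The vanishing of $H^0$ follows from 2.3.1°. A 1-cocycle in $M(X)$ lifts to a generalized cocycle $c$. By 3.3, after passing to a subsequence, there are unitaries $w_n$ with $w_n^{-1}\sigma_g(w_n)\to c_g$ in $M(X)$ for all $g$. By 2.2.2°, applied with scalars $u_g$, the unitary $w_nw_m^{-1}$ is close to a scalar when $n,m$ are large. So $(w_n)$ converges in the complete group $M(X)$, and its limit trivializes $c$.

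2° By [AP, 5.8], this is equivalent to the equality $Z^1(\sigma^\omega)=Z^1(\sigma)^\omega$, which holds by 4.3. Indeed, that equality makes the inverse of the boundary map $\mathcal U(A)^\Gamma/Z^1(\sigma)\to B^2(\sigma)$ continuous. So $B^2(\sigma)$ is a Polish subgroup of $Z^2(\sigma)$, and it is therefore closed.

3° Put $Df(x_0,\dots,x_k)=\prod_i f(x_0,\dots,\hat x_i,\dots,x_k)^{(-1)^i}$. The complex of $\Gamma$-modules
$$0\to M(X)\xrightarrow{D}M(X^2)\xrightarrow{D}M(X^3)\xrightarrow{D}M(X^4)$$
is exact. Indeed, if $Df$ is constant, then fixing a generic value $z$ of $x_0$ shows that $f=D(f(z,\cdot))$ up to a scalar, or that $f$ is constant when it has only one variable.

Let $Q_1=D(M(X^2))$ and $Q_2=D(M(X^3))$. By 1°, $H^0(\Gamma,Q_2)=0$. So $H^1(\Gamma,Q_1)$ embeds in $H^1(\Gamma,M(X^3))=0$. The long exact sequence of $0\to M(X)\to M(X^2)\to Q_1\to0$ now gives the claim. ∎

**6.2. Proposition.** *Suppose that $\Gamma$ contains a direct product $\Gamma_0\times C$, with $\Gamma_0\in\mathcal C$ and $C$ infinite. Then every $v\in Z^2(\sigma)$ has trivial image in $H^2(\Gamma_0,M(X))$.*

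*Proof.* From now on we restrict $v$ to $\Gamma_0\times\Gamma_0$. For $t\in C$, the 2-cocycle identity shows that $\sigma_t(v)v^{-1}$ is the coboundary of $g\mapsto v_{t,g}v_{g,t}^{-1}$.

Let $R\subset\Gamma_0\times\Gamma_0$ be finite and let $\varepsilon>0$. Choose a finite set $W\subset\Gamma$ such that each $v_{g,h}$ with $(g,h)\in R$ is within $\varepsilon$ of a function of the coordinates in $W$. Each coset of $\Gamma_0$ contains at most one element of $C$, so there is $t\in C$ with $tW\cap\Gamma_0W=\emptyset$.

Let $j:X^2\to X$ take the coordinates in $\Gamma_0W$ from $x$, and all other coordinates from $y$. This map is measure preserving and $\Gamma_0$-equivariant. On $R$, the cocycle $v\circ j$ is within $2\varepsilon$ of $v(x)$, and $\sigma_t(v)\circ j$ is within $2\varepsilon$ of $\sigma_t(v)(y)$. Therefore the coboundary
$$\big((v\,\sigma_t(v)^{-1})\circ j\big)\cdot(\sigma_t(v)v^{-1})(y)$$
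is within $4\varepsilon$ of $v(x)v(y)^{-1}$ on $R$.

By 6.1.2°, applied to $\Gamma_0\curvearrowright X^2$, it follows that $v(x)v(y)^{-1}$ is itself a coboundary. We conclude by 6.1.3°. ∎

**6.3. Theorem.** *For a plain Bernoulli action $\sigma$ of $\Gamma$, the natural map $H^2(\Gamma,\mathbb T)\to H^2(\sigma)$ is an isomorphism in each of the following cases.*

*1° $\Gamma$ has a normal subgroup $\Gamma_0\times C$ with $\Gamma_0\in\mathcal C$ and $C$ infinite. This includes all products of two infinite property (T) groups, and $\mathbb F_2\times\mathbb F_2\times\mathbb Z$.*

*2° $\Gamma=SL(n,\mathbb Z)$ with $n\ge9$. In this case $H^2(\sigma)\simeq\mathbb Z/2\mathbb Z$.*

*Proof.* Put $M=M(X)$, and consider the exact sequence
$$H^1(\Gamma,M)\to H^2(\Gamma,\mathbb T)\to H^2(\sigma)\to H^2(\Gamma,M).$$
In both cases $\Gamma\in\mathcal C$, so the first term vanishes by 6.1.1°. We have to show that the image $\bar v\in H^2(\Gamma,M)$ of any $v\in Z^2(\sigma)$ is zero.

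1° If $H$ is a normal subgroup of $H'$ and $H^0(H,M)=H^1(H,M)=0$, then the restriction $H^2(H',M)\to H^2(H,M)$ is injective, by the inflation-restriction sequence. Lemma 6.1.1° allows us to apply this to both inclusions $\Gamma_0\subset\Gamma_0\times C\subset\Gamma$. Since $\bar v$ vanishes on $\Gamma_0$ by 6.2, it vanishes on $\Gamma$.

2° Let $1\to M\to\tilde\Gamma\to\Gamma\to1$ be the extension defined by $\bar v$, and put $J_0=\{1,2,3\}$. For $J_0\subset J\subset\{1,\dots,n\}$ with $|J|\le7$, let $\Gamma_J\simeq SL(|J|,\mathbb Z)$ be the corresponding block subgroup. It has property (T), and it forms a direct product with a copy of $SL(2,\mathbb Z)$ on two other indices. By 6.2, the extension has a splitting $s_J$ over $\Gamma_J$.

Since $H^1(\Gamma_{J_0},M)=0$, we can conjugate each $s_J$ by an element of $M$ so that it extends $s_{J_0}$. If $J\subset J'$, then $s_J$ and the restriction of $s_{J'}$ are conjugate by an element of $M$, because $H^1(\Gamma_J,M)=0$. This element is fixed by $\Gamma_{J_0}$, so it is trivial. The splittings are thus compatible.

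By [M, §10], $\Gamma$ is presented by the elementary matrices $e_{ij}$, subject to the Steinberg relations and to $(e_{12}e_{21}^{-1}e_{12})^4=1$. Each relation involves at most four indices, so it takes place in some $\Gamma_J$. Hence $e_{ij}\mapsto s_{J_0\cup\{i,j\}}(e_{ij})$ splits the extension, and $\bar v=0$. Finally, $H_2(SL(n,\mathbb Z),\mathbb Z)\simeq\mathbb Z/2\mathbb Z$ for $n\ge5$ [M, §§5, 10]. ∎

**6.4. Final remarks.**

*6.4.1. The role of non-amenability.* Let $\Gamma=N\rtimes\mathbb F_3$, with $N$ infinite amenable and $\mathbb F_3=\langle a,b,b'\rangle$. The restriction to $N$ of a plain Bernoulli action is not strongly ergodic, so $A^\omega$ contains an $N$-invariant projection $p$ of trace $1/2$. The formulas $c_a=2p-1$ and $c_b=c_{b'}=1$ define a $\{\pm1\}$-valued cocycle of $\mathbb F_3$ with values in the $N$-fixed subalgebra. It extends to a cocycle of $\Gamma$ that is trivial on $N$.

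If $c^w$ were constant, then $w$ would be constant by 2.3.1° applied to $\langle b,b'\rangle$. So $p$ would be a scalar, which it is not. Thus Theorem 4.3 fails for $\mathbb Z\times\mathbb F_3$, and for $\mathbb Z^2\rtimes\mathbb F_3$ with $\mathbb F_3\subset SL(2,\mathbb Z)$ of finite index. The Bernoulli actions of these groups are nevertheless cocycle superrigid, by [P3] and [P2] respectively. In particular, "non-amenable" cannot be weakened to "infinite" in 2.4(a), nor for one of the two subgroups in 2.4(b).

*6.4.2. Non weak-OE actions.* Let $\Gamma$ be as in 5.2, and suppose that it has a proper non-amenable subgroup $H$. Take the product of $\sigma$ with $\Gamma\curvearrowright\Gamma/H$ if the index is finite, and with $\Gamma\curvearrowright[0,1]^{\Gamma/H}$ otherwise. The resulting action is free and ergodic, but not ergodic for $H$. By 2.3.2° and 5.2.2°, it is not weakly OE to $\sigma$. This gives a partial answer to the question in [AP, 5.7.3] on non weak-OE actions of property (T) groups. It leaves out, in particular, groups all of whose proper subgroups are amenable.

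*6.4.3. Other targets and other actions.* Our arguments do not treat general $\mathcal U_{fin}$ targets, where local rigidity only provides partial isometries. We also do not know whether $Z^1(\sigma^\omega)=Z^1(\sigma)^\omega$ holds for every ergodic action of a property (T) group. Finally, the calculation of $H^2(\sigma)$ for Bernoulli actions of $SL(n,\mathbb Z)$ is left open for $3\le n\le8$; the case $n=3$ is singled out in [J].
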